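\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbf{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\pf}{\noindent\emph{Proof:} }
\newcommand{\done}{\hfill$\blacksquare$\medskip}

\begin{document}
\title{Global well-posedness and scattering for the defocusing, conformal wave equation in two dimensions with arbitrary data in the critical Sobolev space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract:} We show that every solution of the defocusing quintic wave equation on $\R^{1+2}$ with data in $\dot H^{1/2}\times\dot H^{-1/2}$ is global and scatters, with a spacetime bound that depends only on the norm of the data. No symmetry, additional regularity, spatial decay, or a priori bound is assumed.

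\section{Introduction}
We study the defocusing quintic wave equation in the plane,
\begin{equation}\label{nlw}
u_{tt}-\Delta u+u^5=0,\qquad u[0]:=(u(0),u_t(0))=(u_0,u_1),\qquad x\in\R^2,
\end{equation}
with $u$ real. This is the case $d=2$ of the conformal wave equation
\begin{equation}\label{conf}
u_{tt}-\Delta u+|u|^{4/(d-1)}u=0,\qquad x\in\R^d,
\end{equation}
which for $d=3$ is the cubic equation. The energy
\begin{equation}
E(u)=\int \frac12u_t^2+\frac12|\nabla u|^2+\frac16u^6\,dx
\end{equation}
is conserved by (\ref{nlw}). The scaling $u\mapsto\lambda^{1/2}u(\lambda t,\lambda x)$ preserves the equation, the $L^6_{t,x}$ norm, and the norm of the data in
\[
\HH=\dot H^{1/2}(\R^2)\times\dot H^{-1/2}(\R^2).
\]
Data in $\HH$ typically have infinite energy, and no known conservation law bounds the $\HH$ norm.

\begin{definition}[Solutions and scattering]
A solution on an interval $I\ni0$ is a function with $u[\cdot]\in C(I;\HH)$ that lies in $L^6_{t,x}$ on compact subintervals and satisfies Duhamel's formula. A global solution scatters if there are free waves $\ell_\pm$ such that $\|u[t]-\ell_\pm[t]\|_{\HH}\to0$ as $t\to\pm\infty$.
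\end{definition}

Lindblad and Sogge \cite{LS} proved that (\ref{nlw}) is locally well-posed in $\HH$ and that small data scatter. A solution whose $L^6_{t,x}$ norm is finite on its maximal interval is global and scatters. It is conjectured that (\ref{conf}) is globally well-posed and scattering for all data in $\dot H^{1/2}\times\dot H^{-1/2}$; see \cite{D4}. Dodson \cite{D1} took the first step at the critical scaling by treating $d=3$ and radial data in $B^2_{1,1}\times B^1_{1,1}$. He later reached the Sobolev space.

\begin{theorem}
For $d\ge3$, (\ref{conf}) is globally well-posed and scattering for radial data in $\dot H^{1/2}\times\dot H^{-1/2}$.
\end{theorem}
\pf See \cite{D2} for $d=3$ and \cite{D3} for $d>3$. \done

These proofs depend on estimates that hold only for radial functions. Without symmetry, the cubic equation in $\R^3$ was shown to be globally well-posed in $H^s\times H^{s-1}$ for $s>3/4$ in \cite{KPV} and for $s>13/18$ in \cite{Roy}. Su and Zhao \cite{SZ} recently reached all $s>1/2$ for the cubic Schr\"odinger equation, and raised the corresponding question for the wave equation. Nonradial global well-posedness in critical Besov spaces built on $L^1$ is proved in \cite{D5}. For data of finite conformal energy, decay is classical \cite{GV}.

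We prove the full conjecture in two dimensions. To our knowledge this case was open even for radial data.

\begin{theorem}\label{main}
For every $(u_0,u_1)\in\HH$, the solution of (\ref{nlw}) is global and scatters. There is a nondecreasing function $C:[0,\infty)\to[0,\infty)$ such that
\begin{equation}\label{unif}
\|u\|_{L^6(\R\times\R^2)}\le C(\|(u_0,u_1)\|_{\HH}).
\end{equation}
\end{theorem}

Most of the work goes into a bound on finite time intervals.

\begin{theorem}\label{finite}
There are absolute constants $\eta_0>0$ and $C$ with the following property. If $\|u[0]\|_{\HH}\le A$ and $\|P_{>N_0}u[0]\|_{\HH}\le\eta_0$, then $u$ is global, and for all $T>0$,
\[
\|u\|_{L^6([0,T]\times\R^2)}\le C(2+A+N_0T)^C.
\]
\end{theorem}

Here is the idea. If the low frequencies of $u$ have energy $E$, then the integral of their sixth power over every light cone is $O(E)$. This makes them a perturbative potential, for all time, for waves of frequency much larger than $E$. The difficulty is that the low frequencies also generate high frequencies. They may do so about $ET$ times before time $T$, and each time they may draw energy from the rough part of the data.

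We show that what they generate at frequency $N$ has size $e^{-cN/E}$, uniformly in time. This defeats the number of repetitions once $N\gg E\log(ET)$. Since the dyadic pieces of the data are square summable, there are arbitrarily large $N$ for which the energy below frequency $N$ is $o(N/\log N)$, which is exactly enough. The exponential bound rests on a new linear estimate, theorem \ref{log}. It bounds the flux of a wave by the flux of its source, losing only the $2/3$ power of the logarithm of its energy.

Several ingredients are borrowed. Almost conservation of a truncated energy is the I-method of \cite{CKSTT}, and long time estimates for high frequencies go back to \cite{D6}. Frequency envelopes are from \cite{Tao}. The use of flux to bound the distant part of Duhamel's integral appears in \cite{Pe}. Lemma \ref{weight} is in the tradition of \cite{RV}, and its summation follows \cite{KT}. Theorem \ref{log} has the form of the inequality of \cite{BG}, and the splitting in lemma \ref{near} is modeled on \cite{He}. Exponential Fourier weights are standard in the study of analyticity \cite{FT}. The last two sections use conformal compactification, as in \cite{BSZ}, and a profile decomposition, as in \cite{D1}.

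\medskip\noindent\textbf{Remark:} The proof uses that $u^5$ is a polynomial, so it does not apply to (\ref{conf}) with $d\ge4$. The function in (\ref{unif}) is not explicit.\medskip

Section two introduces the function spaces, and section three proves the logarithmic estimate. Theorem \ref{finite} is proved in section four, scattering in section five, and (\ref{unif}) in section six.

\section{Flux norms and linear estimates}
Write $z=(t,x)$ and $\Box=\partial_t^2-\Delta$. Frequency always means spatial frequency. The projection $P_{\le K}$ has a smooth radial symbol with values in $[0,1]$, equal to one for $|\xi|\le K$ and to zero for $|\xi|\ge2K$. Put $P_K=P_{\le K}-P_{\le K/2}$ and $P_{>K}=1-P_{\le K}$. Sums in $K,R,\lambda,\mu$ run over powers of two. Functions on a time interval are extended by zero.

The Strichartz estimate \cite{St,LS} is
\begin{equation}\label{str}
\|f\|_{L^6}+\sup_t\|f[t]\|_{\HH}\lesssim\|f[0]\|_{\HH}+\|\Box f\|_{L^{6/5}}.
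\end{equation}
In particular the retarded and advanced inverses $\Box_+^{-1}$ and $\Box_-^{-1}$ map $L^{6/5}$ to $L^6$. Let $\DD G$ be the solution of $\Box f=G$, $f[0]=0$.

\begin{lemma}[Perturbation lemma]\label{pert}
Let $\ell$ be a free wave with data in $\HH$. Suppose that $\tilde u=\ell-\DD(\tilde u^5)+e$ on $I\times\R^2$, where $\|\tilde u\|_{L^6}\le M$ and $\|e\|_{L^6}$ is sufficiently small in terms of $M$. Then the solution with $u[0]=\ell[0]$ exists on $I$, and $\|u-\tilde u\|_{L^6}\lesssim_M\|e\|_{L^6}$.
\end{lemma}
\pf Divide $I$ into $O(1+M^6)$ intervals on which $\tilde u$ is small in $L^6$, and apply (\ref{str}) on each in turn. \done

For a $1$-Lipschitz function $\psi:\R^2\to[0,T]$, put
\[
q_\psi(f)=\int\big(|\nabla f+f_t\nabla\psi|^2+(1-|\nabla\psi|^2)|f_t|^2\big)(\psi(x),x)\,dx,
\qquad\|f\|_{\EE}^2=\sup_\psi q_\psi(f).
\]
The energy identity reads
\begin{equation}\label{enid}
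q_\psi(f)=q_0(f)+2\,\mathrm{Re}\iint_{0<t<\psi(x)}\Box f\,\overline{f_t}.
\end{equation}
A \emph{cone} is the graph of a function $\psi(x)=t_0\pm|x-x_0|$, and a \emph{unit slab} is the corresponding set $\{|t-\psi(x)|\le1\}$. For a free wave $f$ and a cone $\psi$, (\ref{enid}) gives
\begin{equation}\label{freeflux}
\|\nabla_x[f(\psi(x),x)]\|_{L^2(\R^2)}\le\|f[0]\|_{\dot H^1\times L^2}.
\end{equation}
If $f$ has frequency $O(1)$, then $|f|^p\lesssim|f|^p*_x\langle x\rangle^{-10}$. Consequently, for $p=2,6$, uniformly over all circles,
\begin{equation}\label{trace}
\int_{|x-x_0|=r}|f(t,x)|^p\,ds\lesssim\|f(t)\|_{L^p(\R^2)}^p.
\end{equation}

\begin{definition}[Flux norms]
With the first supremum taken over all cones, let
\begin{align*}
\|f\|_{F_K}&=\sup_\psi\|f\|_{L^6(|t-\psi(x)|\le1/K)},&
\|f\|_F&=\sup_KK^{1/6}\|f\|_{F_K},\\
\|f\|_{S_K}&=\sup_{\|a\|_{F_K}\le1}\|a^2f\|_{L^2},&
\|G\|_{Y_K}&=\inf_{|G|\le b^2g}\|b\|_{F_K}^2\|g\|_{L^2}.
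\end{align*}
\end{definition}
The triangle inequality for $Y_K$ follows by normalizing $\|b_i\|_{F_K}^2=\|g_i\|_{L^2}$ and taking $b^4=\sum b_i^4$, $g^2=\sum g_i^2$. These norms and $\|\cdot\|_\EE$ are invariant under spatial translations, so convolution with an $L^1(\R^2)$ kernel is bounded in each. As $K$ grows, the $F_K$ norm decreases and the $S_K$ norm increases. Also $\|f\|_F^6\le2\sup_\psi\int|f(\psi(x),x)|^6dx$. By H\"older's inequality,
\begin{gather}
\|f\|_{F_K}\le\|f\|_{L^6}\le\|f\|_{S_K},\qquad\|G\|_{Y_K}\le\|G\|_{L^{6/5}},\label{emb}\\
\|abf\|_{L^2}\le\|a\|_{F_K}\|b\|_{F_K}\|f\|_{S_K},\qquad
\|abg\|_{Y_K}\le\|a\|_{F_K}\|b\|_{F_K}\|g\|_{L^2}.\label{prod}
\end{gather}
If $f$ has frequency $O(K)$, then
\begin{equation}\label{bern}
\|f\|_F\lesssim K^{1/6}\|f\|_{F_K}.
\end{equation}
To see this, rescale to $K=1$. Thick slabs are covered by unit slabs. For $\theta\le1$ use $1_{|t-\psi|\le\theta}*_x\langle x\rangle^{-10}\lesssim\theta\langle t-\psi\rangle^{-5}$.

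A \emph{wave kernel} is a function $k(z)=\int e^{i(x\cdot\xi\pm t|\xi|)}\beta(|\xi|)d\xi$ with $\beta\in C_c^\infty(0,\infty)$. By stationary phase,
\begin{equation}\label{disp}
|k(z)|\lesssim\langle t\rangle^{-1/2}\langle\phi(z)\rangle^{-10},\qquad\phi(z):=\big||t|-|x|\big|.
\end{equation}
Fix a smooth partition $1=\sum_{R\ge1}\eta_R(t)$ with $\eta_R$ supported in $|t|\le2R$. For $R\ge2$ take $\eta_R=\eta(t/R)$, vanishing for $|t|\le R/2$. We write $k_R$ for either $\eta_Rk$ or $1_{t>0}\eta_Rk$.

Call $a\ge0$ \emph{admissible} if $|\{a>\mu\}\cap\Sigma|\le\mu^{-6}$ for all $\mu$ and all unit slabs $\Sigma$. This holds if $\|a\|_{F_1}\le1$. Put $a_\mu=a1_{\mu<a\le2\mu}$ and $\gamma(s)=\min(s,1/s)^{1/8}$.

\begin{lemma}\label{weight}
If $a$ and $b$ are admissible, then
\begin{equation}\label{piece}
\|a_\mu^2\,k_R*(b_\lambda^2g)\|_{L^2}\lesssim\gamma(R\mu^4)\gamma(R\lambda^4)\|g\|_{L^2}.
\end{equation}
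The operators $g\mapsto a^2\,k*(b^2g)$ and $g\mapsto a^2\,(1_{t>0}k)*(b^2g)$ have norm $O(1)$ on $L^2$. For a free wave $\ell$ of frequency $\sim1$,
\begin{equation}\label{hom}
\|a^2\ell\|_{L^2}+\|\ell\|_{L^{6,2}}\lesssim\|\ell[0]\|_{\HH}.
\end{equation}
\end{lemma}
\pf Let $A=\{a>\mu\}$ and $A'=\{b>\lambda\}$. Convolution with $k_R$ has norm $O(R)$ on $L^2$. By (\ref{disp}) and Schur's test,
\begin{equation}\label{schur}
\|1_Ak_R*(1_{A'}g)\|_{L^2}\lesssim R^{-1/2}\mu^{-3}\lambda^{-3}\|g\|_{L^2}.
\end{equation}
Since $\sum_R\min(R,R^{-1/2}\mu^{-6})\lesssim\mu^{-4}$, a $TT^*$ argument gives $\|1_A\ell\|_{L^2}\lesssim\mu^{-2}\|\ell[0]\|_{\HH}$. Cut $g$ into time intervals of length $R$ and use Minkowski's inequality on each. This gives $\|1_Ak_R*g\|_{L^2}\lesssim R^{1/2}\mu^{-2}\|g\|_{L^2}$.

Set $s=R\mu^4$ and $s'=R\lambda^4$. The last bound, its adjoint, and (\ref{schur}) show that the operator in (\ref{piece}) has norm
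\[
\lesssim\min\big(s^{1/2},s'^{1/2},(ss')^{-1/4}\big)\le\gamma(s)\gamma(s').
\]
The sum over $R$ decays geometrically in $|\log(\lambda/\mu)|$, so Schur's test in $\lambda,\mu$ gives the second claim. Another $TT^*$ argument bounds $\|a^2\ell\|_{L^2}$. Finally, every $a$ in the unit ball of $L^{6,\infty}$ is admissible, so $|\ell|^2\in L^{3,1}$ by duality. \done

\begin{lemma}\label{lin}
On any interval $[0,T]$, with a constant independent of $T$,
\[
\|P_Kf\|_{S_K}+K^{-1}\|P_Kf_t\|_{S_K}+K^{-1/2}\|P_Kf\|_{\EE}
\lesssim\|P_Kf[0]\|_{\HH}+\|P_K\Box f\|_{Y_K}.
\]
\end{lemma}
\pf Rescale to $K=1$. Lemma \ref{weight} bounds the first two terms. For the third use (\ref{enid}) and $\iint|Gh|\le\|G\|_{Y_1}\|h\|_{S_1}$. \done

\section{A logarithmic estimate}
\begin{theorem}\label{log}
Let $G\in C([0,T];L^{6/5}(\R^2))$ be complex valued, with frequency in $[\frac12,2]$, and let $f=\DD G$. Suppose that $\|G\|_{L^{6/5}(\Sigma)}\le1$ for every unit slab $\Sigma$, and that $\|f\|_{\EE}\le B$ with $B\ge2$. Then, with a constant independent of $T$,
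\[
\|f\|_{F_1}\lesssim(\log B)^{2/3}.
\]
\end{theorem}

Choose $\beta\in C_c^\infty(0,\infty)$ equal to one on $[\frac12,2]$. Let $\mathcal S$ be the kernel of $\beta(|D|)\sin(t|D|)/|D|$. Put $\KK=1_{t>0}\mathcal S$ and $\KK_R=\eta_R\KK$, so that $f=\KK*G$ on $[0,T]$. Fix a unit slab and translate its vertex to the origin. Thus
\[
\Sigma=\{|t-\psi(x)|\le1\},\qquad\psi(x)=\pm|x|.
\]
Let $U=C_1B^{225}$, where $C_1$ is a large absolute constant. We treat separately the parts of $G$ in $\{\phi\le U\}$ and in $\{\phi>U\}$. The first lemma expresses that a ray coming from far outside the cone crosses $\Sigma$ quickly.

\begin{lemma}\label{cross}
If $M\ge1$ and $g$ is supported in $\{\phi\ge M\}$, then
\[
\|\KK_R*g\|_{L^2(\Sigma)}\lesssim RM^{-1/2}\|g\|_{L^2}.
\]
\end{lemma}
\pf We may assume $M\ge1000$. If $R\le M/100$, the kernel is only evaluated where $|x|\ge M/2$, and (\ref{disp}) suffices. So let $R>M/100$.

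Cut $g$ into time intervals of length $R$, and separate the variables in $1_{t>t'}\eta((t-t')/R)$ by Fourier inversion. Foliate $\Sigma$ by cones, and reflect time if necessary. After changing $R$ and $M$ by constant factors, it suffices to prove
\begin{equation}\label{crossred}
\int_{|x|\in J}|k*g(|x|,x)|^2dx\lesssim R^2M^{-1}\|g\|_{L^2}^2.
\end{equation}
Here $k$ is a wave kernel, $J$ is an interval of length $R\gtrsim M$, and $g$ is supported in $\{t\in J,\ \phi\ge M\}$. By (\ref{trace}), the region $|x|\le1$ contributes $O(R)\|g\|_{L^2}^2$, which is acceptable.

Write $x=r\omega$ and $L=\partial_t+\omega\cdot\nabla$, and let a tilde denote restriction to the cone $t=r$. Suppose that $\chi(r)$ is smooth and supported in $r\sim r_0\ge1$, with $|\chi|+\int|\chi'|\lesssim1$. We claim that free waves $h,h'$ of frequency $\sim1$ satisfy
\begin{equation}\label{bil}
\Big|\int\chi\,\widetilde{Lh}\ \overline{\tilde h'}\,dx\Big|\lesssim\|h[0]\|_{\HH}\|h'[0]\|_{\HH}.
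\end{equation}
Indeed, write $h=\partial_tp$ with $p$ a free wave. The chain rule gives $\Delta\tilde p=2\widetilde{Lh}+\tilde h/r$. Substitute this and integrate by parts once. The term $\chi\nabla\tilde p\cdot\nabla\overline{\tilde h'}$ is bounded by (\ref{freeflux}). The terms containing $\chi'$ or $\chi/r$ are bounded by (\ref{trace}).

Let $\sigma(z)=t^2-|x|^2$. Integration by parts in $\xi$ gives wave kernels $k_1,\dots,k_4$ such that
\[
k=\partial_tk_1,\qquad xk=-t\nabla k_1+\nabla k_2,\qquad\sigma k=tk_3+k_4.
\]
If $z=(r,r\omega)$ and $z-z'=(\tau,y)$, then
\begin{equation}\label{sigma}
\sigma(z')=\tau^2-|y|^2-2r(\tau-\omega\cdot y).
\end{equation}
Therefore
\begin{equation}\label{ident}
\sigma(z')k(z-z')=\big(-2r\tau Lk_1+2r\,\omega\cdot\nabla k_2+\tau k_3+k_4\big)(z-z').
\end{equation}

Split $g=\sum_sg_s$ dyadically, according to $|t'|+|x'|\sim s$. On the support of $g_s$ we have $|\sigma|\gtrsim Ms$. Moreover,
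\[
\|g_s\|_{L^1_tL^2_x}\lesssim n_s:=\min(s,R)^{1/2}\|g_s\|_{L^2}.
\]
Assume in addition that $\chi$ is supported within $O(R)$ of $J$. Then
\begin{equation}\label{ss}
\Big|\int\chi\,\widetilde{k*g_s}\ \overline{\widetilde{k*g_{s'}}}\,dx\Big|\lesssim\frac{r_0R}{Ms}\,n_sn_{s'}.
\end{equation}
To prove this, integrate (\ref{ident}) against $g_s/\sigma$, and write $\tau=(t-t_J)-(t'-t_J)$ with $t_J\in J$. The first term is bounded by (\ref{bil}), applied with the cutoffs $\chi r/r_0$ and $\chi r(r-t_J)/(r_0R)$. The other terms have coefficients $O(r_0+R)$. For them (\ref{trace}) gives a factor $\min(r_0,R)$, and $(r_0+R)\min(r_0,R)\le2r_0R$.

We use (\ref{ss}) for $s\ge s'$. If $J\subset[-2R,2R]$, then $n_sn_{s'}/s\le(s'/s)^{1/2}\|g_s\|_{L^2}\|g_{s'}\|_{L^2}$. Summing in $s,s'$ and over dyadic $r_0\lesssim R$ gives (\ref{crossred}). Otherwise we may assume $J\subset[R,\infty)$. Then one cutoff with $r_0\ge R$ covers $J$, and only $s,s'\gtrsim r_0$ occur. Now $r_0n_sn_{s'}/s\lesssim R(s'/s)\|g_s\|_{L^2}\|g_{s'}\|_{L^2}$, and (\ref{crossred}) follows again. \done

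\begin{lemma}\label{near}
$\|\KK*(1_{\phi\le U}G)\|_{L^6(\Sigma)}\lesssim(\log U)^{2/3}$.
\end{lemma}
\pf Let $H$ be supported in $\Sigma$, with $\|H\|_{L^{6/5}}=1$. The functions $a=|H|^{1/5}$ and $b=1_{\phi\le U}|G|^{1/5}$ are admissible, and $\iint_{\phi\le M}b^6\lesssim M$ for $M\ge1$. We must sum
\[
I(R,\lambda,\mu)=\big|\big\langle\KK_R*(1_{\lambda<b\le2\lambda}G),\,1_{\mu<a\le2\mu}H\big\rangle\big|.
\]
Let $\Theta>0$, and divide the triples into three classes.

In the first class, $R\lambda^4$ or $R\mu^4$ lies outside $[U^{-8},U^8]$. By (\ref{piece}), these triples contribute
\[
\lesssim U^{-1/2}\sum\gamma(R\lambda^4)^{1/2}\gamma(R\mu^4)^{1/2}\|b_\lambda^3\|_{L^2}\|a_\mu^3\|_{L^2}
\lesssim U^{-1/2}\|b^3\|_{L^2}\lesssim1.
\]

In the second class, $R^{1/2}\lambda\mu\ge\Theta$. Then $R^{-1/2}b_\lambda^5(z')a_\mu^5(z)\le\Theta^{-1}b_\lambda^6(z')a_\mu^6(z)$. By (\ref{disp}), these triples contribute
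\[
\lesssim\Theta^{-1}\iint a^6(z)\langle\phi(z-z')\rangle^{-10}b^6(z')\,dz'dz\lesssim\Theta^{-1}.
\]

The remaining triples satisfy $R\lambda^2\mu^2<\Theta^2$ and $|\log(\lambda/\mu)|\lesssim\log U$. Lemma \ref{cross} and the trivial $L^2$ bound give
\[
I(R,\lambda,\mu)\lesssim R\lambda^2\mu^2\sum_{1\le M\lesssim U}M^{-1/2}\|1_{\langle\phi\rangle\sim M}b_\lambda^3\|_{L^2}\|a_\mu^3\|_{L^2},
\]
with $M$ dyadic. The sum in $R$ gives $\Theta^2$. By Cauchy--Schwarz, the sum in $\lambda,\mu$ gives $M^{1/2}\log U$. There are $O(\log U)$ values of $M$.

The total is $O(1+\Theta^{-1}+\Theta^2\log^2U)$. Take $\Theta=(\log U)^{-2/3}$. \done

The energy hypothesis enters only in the next lemma.

\begin{lemma}\label{far}
$\|\KK*(1_{\phi>U}G)\|_{L^6(\Sigma)}\lesssim1$.
\end{lemma}
\pf \emph{Step 1: reduction to a free wave.} Let $G^+$ and $G^-$ be the parts of $1_{\phi>U}G$ above and below the graph of $\psi$. Let $g$ be the free wave $\mathcal S*G^-$. Then
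\[
\KK*(1_{\phi>U}G)-g=\beta(|D|)\big(\Box_+^{-1}G^++\Box_-^{-1}G^-\big).
\]
On $\{|t-\psi|\le j\}$, the expression in parentheses depends only on the source in that same set. By (\ref{str}), its $L^6$ norm there is $O(j^{5/6})$ for $j\ge1$. The kernel of $\beta(|D|)$ decays rapidly, so the right side is $O(1)$ in $L^6(\Sigma)$. It remains to estimate $g$.

The indicator of $\{\phi>U,\ t<\psi\}$ is $1_{t<-|x|-U}$ if $\psi=-|x|$. If $\psi=|x|$, it equals almost everywhere
\[
1_{t<-|x|-U}+1_{t<|x|-U}-1_{t<-||x|-U|}.
\]
For any $1$-Lipschitz $\psi_1$ and any free wave $h$, the polarized form of (\ref{enid}) gives
\[
\Big|\iint_{t<\psi_1}G\,\overline{h_t}\Big|\le B\|h[0]\|_{\dot H^1\times L^2}.
\]
Here we first truncate $\psi_1$ to the time interval of $G$. By duality, $\|g[0]\|_{\HH}\lesssim B$.

Put $m_\mu=\mu^6|\{|g|>\mu\}\cap\Sigma|$. By (\ref{hom}), $\sum_\mu m_\mu^{1/3}\lesssim B^2$. We will show that $m_\mu\lesssim B^{-3}$. This gives $\sum_\mu m_\mu\lesssim1$ and proves the lemma.

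Foliate $\Sigma$ by cones, and translate and reflect time. It suffices to show that $\tilde g(x)=g(|x|,x)$ satisfies
\begin{equation}\label{weak}
|\{|\tilde g|>\mu\}|\lesssim B^{-3}\mu^{-6}.
\end{equation}
We will use only the bound on $g[0]$, the slab bound on $G^-$, and the fact that $G^-$ is supported in $\{\phi\ge U/2\}$.

\emph{Step 2: smoothing along the cone.} Define $\rho$ by $\mu=B^{-5/4}\rho^{-1/2}$. Write $z-z'=(\tau,y)$, where $z$ is on the cone and $z'$ is in the support of $G^-$.

The set where $\langle\tau\rangle\sim R$ and $j\le|\tau|-|y|<j+1$ lies in two unit slabs and has measure $O(R(R+|j|))$. It meets the support of $G^-$ only if $R+|j|\gtrsim U$. So (\ref{disp}) and H\"older's inequality give $|\tilde g|\lesssim U^{-1/6}$. If $\rho<1$, the set in (\ref{weak}) is therefore empty.

Let $\rho\ge1$. Fix a smooth probability density $\zeta$ supported in the unit disc, and set $\tilde g_\rho(x)=\int\zeta(h)\tilde g(x+\rho h)\,dh$. By (\ref{freeflux}) and (\ref{trace}),
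\[
\|\tilde g-\tilde g_\rho\|_{L^2}^2+\|\tilde g\|_{L^2(|x|\le10\rho^2)}^2\lesssim\rho^2B^2=B^{-3}\mu^{-4}.
\]
By Chebyshev's inequality and the choice of $U$, (\ref{weak}) will follow from
\begin{equation}\label{point}
|\tilde g_\rho(x)|\lesssim U^{-1/180}\rho^{-1/2}\qquad\text{for }|x|\ge10\rho^2.
\end{equation}

\emph{Step 3: the smoothed kernel.} Rotate so that $x=re_1$, and let $z=(r,x)$. Then $\tilde g_\rho(x)$ is a sum of two terms, of the form $\kappa*G^-(z)$ and $\bar\kappa*G^-(z)$, where
\[
\kappa(\tau,y)=\int e^{i(\tau|\xi|-y\cdot\xi)}m(\xi)\,d\xi,\qquad
m(\xi)=\beta_1(|\xi|)\int\zeta(h)e^{i|\xi|q(h)}e^{i\rho h\cdot(|\xi|e_1-\xi)}dh.
\]
Here $\beta_1\in C_c^\infty(0,\infty)$ and $q(h)=|x+\rho h|-r-\rho h_1$. Since $r\ge10\rho^2$, the function $q$ and its derivatives are $O(1)$ on the unit disc. In polar coordinates $\xi=s(\cos\alpha,\sin\alpha)$, $|\alpha|\le\pi$, we thus have
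\begin{equation}\label{symb}
|\partial_s^i\partial_\alpha^jm|\lesssim_{i,j,n}\rho^j\langle\rho\alpha\rangle^{-n}.
\end{equation}
Let $W=U^{1/30}$. It follows that
\begin{align}
\|\kappa(\tau)\|_{L^2}^2&\lesssim\rho^{-1},\label{k0}\\
|\kappa|&\lesssim|\tau|^{-1/2}\langle|\tau|-|y|\rangle^{-10}&&\text{if }|\tau|\ge\rho^2,\label{k1}\\
|\kappa|&\lesssim\rho^{-1}\Big\langle\frac{\tau-y_1}{W}\Big\rangle^{-10}\Big\langle\frac{y_2}{W\rho}\Big\rangle^{-10}&&\text{if }|\tau|\le W\rho^2.\label{k2}
\end{align}
The first bound is Plancherel's theorem.

For (\ref{k1}), suppose first that $|y|\ge|\tau|/2$. Then $m$ is smooth in $\alpha$ at scale $|y|^{-1/2}$. By stationary phase, the angular integral equals $|y|^{-1/2}\sum_\pm e^{\pm is|y|}a_\pm(s)$, with $a_\pm$ uniformly smooth. Now integrate by parts in $s$. If $|y|<|\tau|/2$, integrate by parts in $s$ directly.

For (\ref{k2}), write the phase as $(\tau-y_1)\xi_1-y_2\xi_2+\tau(|\xi|-\xi_1)$. By (\ref{symb}), each application of $\partial_{\xi_1}$ or $\rho^{-1}\partial_{\xi_2}$ to $e^{i\tau(|\xi|-\xi_1)}m$ costs a factor $O(W)$.

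\emph{Step 4: proof of (\ref{point}).} We divide $\int|\kappa(z-z')||G^-(z')|dz'$ into three parts.

First let $|\tau|\sim R\ge W\rho^2$. By (\ref{k0}) and (\ref{k1}), the $L^6$ norm of $\kappa$ on $\{j\le|\tau|-|y|<j+1\}$ is $O((R\rho)^{-1/6}\langle j\rangle^{-6})$. Apply H\"older's inequality and sum in $j$ and $R$. The result is $O(W^{-1/6}\rho^{-1/2})$.

For $|\tau|\le W\rho^2$ we use the flat slabs $\{j\le\tau-y_1<j+1\}$. Every bounded part of one lies in a unit slab with a distant vertex, so $G^-$ has $L^{6/5}$ norm at most one on each. By (\ref{k2}), the region outside the box
\[
|\tau-y_1|\le W^2,\qquad|y_2|\le W^2\rho
\]
contributes $O(W^{-1}\rho^{-1/2})$.

Inside the box, (\ref{sigma}) gives $|\sigma(z')|\lesssim W^4r$. On the support of $G^-$ we have $|\sigma(z')|\ge U|t'|/2$, so $|t'|\lesssim W^4r/U\ll r$. Hence $r\le2|\tau|\le2W\rho^2$, and $|t'|\lesssim W^5\rho^2/U$. The box meets $O(W^2)$ flat slabs, and the relevant part of each has measure $O(W^7\rho^3/U)$. This last part therefore contributes
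\[
\lesssim\rho^{-1}W^2(W^7\rho^3/U)^{1/6}\le W^{-1}\rho^{-1/2}.
\]
This proves (\ref{point}). \done

Theorem \ref{log} follows from lemmas \ref{near} and \ref{far}.

\section{Proof of global well-posedness}
Data in $\HH\cap(\dot H^1\times L^2)$ give global solutions that remain in this space. Indeed, the energy controls $\|u(t)\|_{L^q}$ for $6\le q<\infty$, and hence the norm of $u^5$ in $L^2\cap\dot H^{-1/2}$. We prove an a priori estimate for these finite energy solutions. Put $\delta=1/20$.

\begin{theorem}\label{apriori}
There are absolute constants $\epsilon>0$ and $C_0$ with the following property. Let $T\ge2$, let $N\ge C_0\log T$ be dyadic, and let $u$ be a finite energy solution such that
\begin{equation}\label{data}
\|P_{>1}u[0]\|_{\HH}\le\epsilon^4,\qquad
\|P_Ku[0]\|_{\HH}\le\epsilon^4N^{-1/2}\max\Big(\frac KN,\frac NK\Big)^\delta\quad\text{for all }K.
\end{equation}
Then $\|u\|_{L^6([0,T]\times\R^2)}\lesssim T^{1/6}$.
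\end{theorem}

We first isolate the high frequencies generated by $P_{\le1}u$. Let $v$ solve
\begin{equation}\label{veq}
\Box v=-(P_{\le N}-P_{\le1})V^5,\qquad V=P_{\le1}u+v,\qquad v[0]=0.
\end{equation}
This is an ordinary differential equation for $L^2$ functions with frequency in $[1,2N]$. The remainder $w=u-V$ has frequency at least one, and satisfies
\begin{equation}\label{weq}
\Box w=-P_{>1}(u^5-V^5)-P_{>N}V^5,\qquad w[0]=P_{>1}u[0].
\end{equation}
For $y\in\{0,\pm e_1,\pm e_2\}$ and $f$ of bounded frequency, define $f_y$ by $\widehat{f_y}(\xi)=e^{y\cdot\xi}\hat f(\xi)$. This is an imaginary translation, so $(fg)_y=f_yg_y$. Finally, put
\[
a=P_{\le4N}u,\qquad\Phi_\psi(f)=\frac12q_\psi(f)+\frac16\int f(\psi(x),x)^6dx.
\]

We make the following bootstrap assumptions on $[0,T']\subset[0,T]$, where $\psi$ ranges over $1$-Lipschitz functions with values in $[0,T']$:
\begin{equation}\label{boot}
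\sup_\psi\Phi_\psi(a)\le\epsilon^6,\qquad
\max_{y,K}K\|P_Kv_y\|_F\le\epsilon,\qquad
\|w\|_{L^6}\le\epsilon.
\end{equation}
By (\ref{data}) they hold strictly at $T'=0$. The three quantities are continuous in $T'$, by (\ref{enid}) and (\ref{trace}). While (\ref{boot}) holds, $V=u-w$ is bounded in $L^6$, so $v$ can be continued by (\ref{str}). It therefore suffices to improve (\ref{boot}). Implicit constants below do not depend on $\epsilon$, $N$ or $T$.

Applying (\ref{boot}) to truncated cones and to time slices gives
\begin{equation}\label{cons}
\|a\|_F+\|V_y\|_F+\sup_t\|(P_{\le1}u)_y(t)\|_{L^6_x}\lesssim\epsilon,\qquad\|a\|_{\EE}\lesssim\epsilon^3.
\end{equation}

\begin{lemma}\label{tail}
We have $\|V_y\|_{L^6}\lesssim\epsilon T^{1/6}$ and $\|P_{>N}V^5\|_{L^{6/5}}\lesssim\epsilon^5N^{-1}$.
\end{lemma}
\pf By (\ref{prod}), lemma \ref{lin}, and (\ref{cons}),
\[
\|v_y^3\|_{L^2}\lesssim\epsilon^2\sum_{K\ge1}\|P_Kv_y\|_{S_K}
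\lesssim\epsilon^2\sum_{K\ge1}\|V_y\|_{F_K}^2\|V_y^3\|_{L^2}\lesssim\epsilon^4\|V_y^3\|_{L^2}.
\]
So $v_y$ can be absorbed, and $\|V_y\|_{L^6}\lesssim\|(P_{\le1}u)_y\|_{L^6}\lesssim\epsilon T^{1/6}$.

The frequencies of $P_{>N}V^5$ lie in $N\le|\xi|\le10N$. Divide this annulus smoothly into four sectors, on each of which $y\cdot\xi\ge|\xi|/2$ for one $y\ne0$. On that sector write $\widehat{V^5}=e^{-y\cdot\xi}\widehat{V_y^5}$. The resulting multipliers have kernels with $L^1$ norm $O(e^{-N/8})$. Hence $\|P_{>N}V^5\|_{L^{6/5}}\lesssim\epsilon^5e^{-N/8}T^{5/6}$, which suffices if $C_0$ is large. \done

Write $w_K=P_Kw$ and
\[
\omega_K=\|w_K\|_{S_K}+K^{-1}\|\partial_tw_K\|_{S_K}+K^{-1/2}\|w_K\|_{\EE}.
\]

\begin{lemma}\label{high}
We have $\omega_K\lesssim\epsilon^4N^{-1/2}\max(K/N,N/K)^\delta$ and $\sum_K\omega_K^2\lesssim\epsilon^8$. In particular $\|w\|_{L^6}\lesssim\epsilon^4$.
\end{lemma}
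\pf Only $K\ge1$ occur. Let $c=|V|+|w|$, so that $\|c\|_{F_1}\lesssim\epsilon$. Then
\[
|u^5-V^5-w^5|\lesssim\sum_{K'}|V|c^3|w_{K'}|.
\]
In (\ref{prod}) we may place $V$ in either $F_K$ or $F_{K'}$. This gives
\[
\|Vc^3w_{K'}\|_{Y_K}\lesssim\epsilon^4\max(K,K')^{-1/6}\omega_{K'}.
\]

Next, write $w^5=\sum_{K'}\big((P_{\le K'}w)^5-(P_{\le K'/2}w)^5\big)$. Only $K'\gtrsim K$ contribute to $P_Kw^5$. Each summand is bounded by $c_{K'}^4|w_{K'}|$ with $\|c_{K'}\|_{L^6}\lesssim\epsilon$. If $\|h\|_{L^6}=1$, then (\ref{prod}) and (\ref{bern}) give
\[
\iint|P_Kh|\,c_{K'}^4|w_{K'}|\lesssim\epsilon^4\|P_Kh\|_{F_{K'}}\omega_{K'}\lesssim\epsilon^4(K/K')^{1/6}\omega_{K'}.
\]
This bounds $P_Kw^5$ in $L^{6/5}$, and so in $Y_K$.

Lemmas \ref{lin} and \ref{tail}, applied to (\ref{weq}), now yield
\[
\omega_K\lesssim d_K+\epsilon^4\sum_{K'}\min\Big(\frac K{K'},\frac{K'}K\Big)^{1/6}\omega_{K'},\qquad
d_K=\|w_K[0]\|_{\HH}+\epsilon^5N^{-1}1_{K\sim N}.
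\]
The sequence $\omega_K$ is bounded, because $\Box w\in L^{6/5}$. For small $\epsilon$ we may therefore iterate, obtaining $\omega_K\lesssim\sum_{K'}\gamma(K/K')d_{K'}$. Since $\delta<1/8$, both claims follow from (\ref{data}). The Littlewood--Paley inequality gives the $L^6$ bound. \done

\begin{lemma}\label{analytic}
We have $K\|P_Kv_y\|_F\lesssim\epsilon^4$ for all $K$ and $y$.
\end{lemma}
\pf Only $1\le K\le2N$ occur. For these $K$ we have $P_Kv=P_KP_{>1}a-w_K$, so $\|P_Kv\|_{\EE}\lesssim K^{1/2}$. The multiplier $e^{y\cdot\xi}$, smoothly localized to $|\xi|\lesssim K$, has a kernel with $L^1$ norm $O(e^{CK})$. Hence
\[
\|P_Kv_y\|_{\EE}\lesssim e^{CK}.
\]
Next, $P_KV_y^5=P_K\big(V_y^5-(P_{\le K/32}V_y)^5\big)$. By (\ref{boot}), $\|P_{>K/32}V_y\|_F\lesssim\epsilon/K$. So for every cone $\psi$,
\[
\|\Box P_Kv_y\|_{L^{6/5}(|t-\psi|\le1/K)}\lesssim\epsilon^5K^{-1}K^{-5/6}.
\]
Rescale to unit frequency, normalize the source, and apply theorem \ref{log}. We may take $\log B\lesssim K+\log(1/\epsilon)$. With (\ref{bern}), this gives
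\[
\|P_Kv_y\|_F\lesssim K^{1/6}\,\epsilon^5K^{-11/6}\big(K+\log(1/\epsilon)\big)^{2/3}\lesssim\epsilon^4K^{-1}.
\]
\done

\noindent\textbf{Remark:} Any exponent larger than $2/3$ in theorem \ref{log} would be insufficient here.

\begin{lemma}\label{energy}
We have $\sup_\psi\Phi_\psi(a)\lesssim\epsilon^8$.
\end{lemma}
\pf Let $I=P_{\le64N}$. By (\ref{data}) and Bernstein's inequality, $\Phi_0(Iu)\lesssim\epsilon^8$. Let $\varphi(h)=N^2\varphi_0(Nh)$ be a Schwartz probability density with frequency at most $N$. Average the energy identity for $Iu$ over translates of $\psi$. This gives
\begin{equation}\label{avg}
\int\varphi(h)\Phi_{\psi(\cdot+h)}(Iu)\,dh=\Phi_0(Iu)+\iint\chi Iu_t\,(Iu)^5-I(\chi Iu_t)\,u^5,
\end{equation}
where $0\le\chi\le1$ has frequency at most $N$.

Write $u=a+b$, where $b=P_{>4N}u=P_{>4N}w$. Then $Iu=a+Ib$. Put $c=|a|+|b|+|Ib|$, so that $\|c\|_{F_1}\lesssim\epsilon$. We have
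\[
u^5=a^5+5a^4b+O(c^3b^2),\qquad(Iu)^5=a^5+5a^4Ib+O(c^3(Ib)^2).
\]
The terms with $a^5$ cancel in (\ref{avg}), since $Ia^5=a^5$. Also $I(\chi a_t)=\chi a_t$. Furthermore $\iint\chi a_ta^4(Ib-b)=0$, since $\chi a_ta^4$ has frequency at most $41N$. What remains is bounded by a sum of terms
\begin{equation}\label{rest}
\iint|h|\,c^3b'^2\qquad\text{and}\qquad\iint|h'|\,a^4|b'|.
\end{equation}
Here $b'\in\{b,Ib\}$, $h'\in\{\chi Ib_t,\,I(\chi Ib_t)\}$, and $h$ is either $h'$ or $a_t$.

By lemma \ref{high}, $\|h'\|_{S_N}\lesssim\epsilon^4N^{1/2}$. So $\|h'\|_F\lesssim\epsilon N$ by (\ref{bern}). To estimate $a_t$ on a cone $\psi$, use $|a_t|\le|\nabla a+a_t\nabla\psi|+|\nabla a|$. The first term is $O(\epsilon^3)$ in $L^2$ and, by Bernstein's inequality, $O(\epsilon^3N)$ in $L^\infty$. The second is $O(\epsilon N)$ in $F$. Thus $\|h\|_F\lesssim\epsilon N$ in every case.

By (\ref{prod}), lemma \ref{high}, and $\delta<1/12$, the first term in (\ref{rest}) is
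\[
\lesssim\Big(\sum_{K\ge N}(\epsilon NK^{-1/6})^{1/2}\epsilon^{3/2}\omega_K\Big)^2\lesssim\epsilon^{12}.
\]
The second is at most
\[
\|a^2h'\|_{L^2}\|a^2b'\|_{L^2}\lesssim\epsilon^6N^{1/2}\sum_{K\ge N}\epsilon^2K^{-1/3}\omega_K\lesssim\epsilon^{12}.
\]
So the left side of (\ref{avg}) is $O(\epsilon^8)$ for every $\psi$.

Finally, $a=\kappa*Iu$, where $\kappa$ is the kernel of $P_{\le4N}$. By Jensen's inequality,
\[
\Phi_\psi(a)\lesssim\int|\kappa(h)|\,\Phi_{\psi(\cdot+h)}(Iu)\,dh.
\]
Since $|\kappa|\lesssim N^2\langle N\,\cdot\,\rangle^{-10}*\varphi$, the lemma follows. \done

For small $\epsilon$, lemmas \ref{high}, \ref{analytic} and \ref{energy} improve (\ref{boot}). So (\ref{boot}) holds on $[0,T]$, and $\|u\|_{L^6}\le\|V\|_{L^6}+\|w\|_{L^6}\lesssim T^{1/6}$ by lemma \ref{tail}. This proves theorem \ref{apriori}.

\medskip\noindent\emph{Proof of theorem \ref{finite}:} The finite energy data $P_{\le n}u[0]$ satisfy the same hypotheses as $u[0]$ and converge to it. By lemma \ref{pert}, we may therefore assume that the energy is finite. Rescale so that $T=1$, and put
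\[
c_M=\sum_K\min(K/M,M/K)^\delta\|P_Ku[0]\|_{\HH}.
\]
Choose a dyadic $N_1\sim C(2+A+N_0)^C$, with $C$ large in terms of $\eta_0$. Then
\[
\sum_{M\ge N_1}c_M^2\lesssim\eta_0^2+A^2(N_0/N_1)^{2\delta}\lesssim\eta_0^2.
\]
So some dyadic $M\in[N_1,N_1^2]$ satisfies $c_M^2\lesssim\eta_0^2/\log N_1$.

Let $N$ be the least power of two with $N\ge2C_0\log N_1$, and let $\Lambda=M/N$. Then $2+2N_0\le\Lambda\le N_1^2$. Also $Nc_M^2\le\epsilon^8$ if $\eta_0$ is a small absolute constant. Rescale so that frequency $\Lambda$ becomes frequency one. Then $M$ becomes $N$, the time interval becomes $[0,\Lambda]$, and (\ref{data}) holds. Theorem \ref{apriori} gives $\|u\|_{L^6}\lesssim\Lambda^{1/6}\le N_1^{1/3}$. Negative times follow by time reversal. \done

Every element of $\HH$ satisfies the hypothesis of theorem \ref{finite} for some $N_0$. Hence (\ref{nlw}) is globally well-posed. The same $A$ and $N_0$ work for all data in a precompact subset of $\HH$.

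\section{Conformal coordinates}
\begin{theorem}\label{scat}
Every solution of (\ref{nlw}) with data in $\HH$ lies in $L^6(\R\times\R^2)$, and hence scatters.
\end{theorem}
\pf Let $\vartheta$ be the distance from a chosen pole of $S^2$. The Penrose map
\[
s\pm\vartheta=2\arctan(t\pm|x|)
\]
identifies $\R^{1+2}$ with $\{|s|+\vartheta<\pi\}\subset\R\times S^2$. Put $\Omega=\cos s+\cos\vartheta$ and $u=\Omega^{1/2}U$. Then $t=\sin s/\Omega$, and (\ref{nlw}) becomes
\begin{equation}\label{cyl}
U_{ss}-\Delta_{S^2}U+\tfrac14U+U^5=0.
\end{equation}
The $L^6$ norms of $u$ and $U$ on corresponding regions agree.

The map on data, $(U,U_s)\mapsto(\Omega^{1/2}U,\Omega^{3/2}U_s)$, is an isomorphism from $\HH(S^2):=H^{1/2}\times H^{-1/2}(S^2)$ to $\HH$. Indeed, the $\dot H^{-1/2}(\R^2)$ inner product has kernel $c/|x-x'|$. Stereographic projection carries this to a multiple of the inverse chordal distance, which has eigenvalue $4\pi/(2l+1)$ on spherical harmonics of degree $l$. The statement for $\dot H^{1/2}$ follows by duality.

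On bounded time intervals, (\ref{str}) holds for the linear part of (\ref{cyl}), with $\HH(S^2)$ in place of $\HH$ \cite{Ka,MSS}. So on such an interval, solutions with a common $L^6$ bound depend on their data in a Lipschitz way in $\HH(S^2)$. Smooth data for (\ref{cyl}) give global smooth solutions, since the equation is energy subcritical.

Choose smooth data $U^n[0]$ that converge in $\HH(S^2)$ to the transform of $u[0]$. Undo the Penrose map, with an arbitrary point of $S^2$ as the pole. This gives finite energy solutions of (\ref{nlw}) whose data converge in $\HH$. By theorem \ref{finite}, they are bounded in $L^6([0,2]\times\R^2)$. The image of this region contains $\{0\le s\le\pi/2,\ \vartheta\le\pi/3\}$. Using finitely many poles, we conclude that $U^n$ is bounded in $L^6([0,\pi/2]\times S^2)$.

It follows that $U^n[\pi/2]$ converges in $\HH(S^2)$. Since (\ref{cyl}) is autonomous, the same argument bounds $U^n$ in $L^6([\pi/2,\pi]\times S^2)$. The cylinder $[0,\pi]\times S^2$ contains the image of the whole half space $t\ge0$. So $u[0]$ is a limit of data whose solutions are bounded in $L^6([0,\infty)\times\R^2)$. Lemma \ref{pert} and time reversal finish the proof. \done

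\section{Profile decomposition}
It remains to prove (\ref{unif}). The group generated by spacetime translations, orthochronous Lorentz transformations, and scaling preserves (\ref{nlw}). It acts isometrically on $L^6$ and on free waves with data in $\HH$.

\begin{theorem}[Ramos \cite{Ra}]
Let $\ell_n$ be free waves with data bounded in $\HH$. Along a subsequence there are free waves $\ell^j$ and group elements $\Gamma_n^j$ such that $\sum_j\|\ell^j[0]\|_{\HH}^2<\infty$ and
\[
\lim_{J\to\infty}\limsup_{n\to\infty}\Big\|\ell_n-\sum_{j\le J}\Gamma_n^j\ell^j\Big\|_{L^6}=0.
\]
For $j\ne k$ the sequences are asymptotically orthogonal, so that $\|\Gamma_n^jf\cdot\Gamma_n^kg\|_{L^3}\to0$ for all $f,g\in L^6$.
\end{theorem}

In the frame of a profile, the initial plane may become null or escape to infinity. We therefore consider the sets $H=\{t>\nu\cdot x+c\}$ with $|\nu|\le1$ and $c\in[-\infty,\infty]$. Define
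\[
\DD_HG=\Box_+^{-1}(1_HG)+\Box_-^{-1}(1_{H^c}G).
\]
For two such sets, $(\DD_H-\DD_{H'})G$ is a free wave with data in $\HH$. It depends only on the restriction of $G$ to the symmetric difference of $H$ and $H'$.

\begin{lemma}\label{prof}
For every such $H$ and every free wave $\ell$ with data in $\HH$, there is $Z\in L^6$ with $Z=\ell-\DD_H(Z^5)$. If $\ell$ is small, we may take $\|Z\|_{L^6}\lesssim\|\ell[0]\|_{\HH}$.
\end{lemma}
\pf For small $\ell$ use a contraction. If $|\nu|<1$ and $c$ is finite, use theorem \ref{scat} and Lorentz invariance.

In general, choose $H'$ with spacelike boundary such that $\ell$ is small in $L^6$ on the symmetric difference $X$ of $H$ and $H'$. A contraction in $L^6(X)$ solves $Z'=\ell-\DD_H(1_XZ'^5)$. Put
\[
\ell'=\ell-(\DD_H-\DD_{H'})(1_XZ'^5),
\]
and let $Z\in L^6$ solve $Z=\ell'-\DD_{H'}(Z^5)$.

Both $H$ and $H'$ contain the future of each of their points, so $\DD_{H'}(1_{X^c}G)=0$ on $X$ for every $G$. Thus on $X$, both $Z$ and $Z'$ solve $f=\ell'-\DD_{H'}(1_Xf^5)$. Uniqueness in $L^6$ for this Cauchy problem gives $Z=Z'$ on $X$. Therefore $Z=\ell-\DD_H(Z^5)$. \done

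\noindent\emph{Proof of (\ref{unif}):} Suppose that $u_n[0]$ is bounded in $\HH$ and $\|u_n\|_{L^6}\to\infty$. Decompose the corresponding free waves $\ell_n$. Let $H_n^j$ be the half space $\{t>0\}$ in the coordinates of the $j$th profile. After passing to a subsequence, $1_{H_n^j}\to1_{H^j}$ almost everywhere for each $j$, with $H^j$ of the above form.

Let $Z^j$ be given by lemma \ref{prof} for $\ell^j$ and $H^j$. Then $\sum_j\|Z^j\|_{L^6}^6<\infty$. By dominated convergence and (\ref{str}),
\[
\Gamma_n^jZ^j=\Gamma_n^j\ell^j-\DD\big((\Gamma_n^jZ^j)^5\big)+o(1)\quad\text{in }L^6.
\]
Set $\tilde u_n=\sum_{j\le J}\Gamma_n^jZ^j$. By orthogonality, $\limsup_n\|\tilde u_n\|_{L^6}$ is bounded independently of $J$, and
\[
\Big\|\tilde u_n^5-\sum_{j\le J}(\Gamma_n^jZ^j)^5\Big\|_{L^{6/5}}\to0.
\]
Consequently $\tilde u_n=\ell_n-\DD(\tilde u_n^5)+e_n^J$, where $\lim_J\limsup_n\|e_n^J\|_{L^6}=0$. For $J$ large, lemma \ref{pert} shows that $\|u_n\|_{L^6}$ stays bounded. This contradiction completes the proof of theorem \ref{main}. \done

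\begin{thebibliography}{99}
\bibitem{BSZ} J. Baez, I. Segal and Z. Zhou, The global Goursat problem and scattering for nonlinear wave equations, \emph{J. Funct. Anal.} 93 (1990).
\bibitem{BG} H. Brezis and T. Gallou\"et, Nonlinear Schr\"odinger evolution equations, \emph{Nonlinear Anal.} 4 (1980).
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Almost conservation laws and global rough solutions to a nonlinear Schr\"odinger equation, \emph{Math. Res. Lett.} 9 (2002).
\bibitem{D6} B. Dodson, Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schr\"odinger equation when $d\ge3$, \emph{J. Amer. Math. Soc.} 25 (2012).
\bibitem{D1} B. Dodson, Global well-posedness and scattering for the radial, defocusing, cubic wave equation with initial data in a critical Besov space, \emph{Anal. PDE} 12 (2019).
\bibitem{D2} B. Dodson, Global well-posedness and scattering for the radial, defocusing, cubic nonlinear wave equation, \emph{Duke Math. J.} 170 (2021).
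\bibitem{D5} B. Dodson, Global well-posedness of the energy subcritical nonlinear wave equation with initial data in a critical space, arXiv:2108.03224.
\bibitem{D4} B. Dodson, Global well-posedness of the radial conformal nonlinear wave equation with initial data in a critical space, arXiv:2206.13586.
\bibitem{D3} B. Dodson, Sharp global well-posedness and scattering for the radial conformal nonlinear wave equation, preprint (2023).
\bibitem{FT} C. Foias and R. Temam, Gevrey class regularity for the solutions of the Navier--Stokes equations, \emph{J. Funct. Anal.} 87 (1989).
\bibitem{GV} J. Ginibre and G. Velo, Conformal invariance and time decay for nonlinear wave equations I, II, \emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} 47 (1987).
\bibitem{He} L. Hedberg, On certain convolution inequalities, \emph{Proc. Amer. Math. Soc.} 36 (1972).
\bibitem{Ka} L. Kapitanski, Some generalizations of the Strichartz--Brenner inequality, \emph{Leningrad Math. J.} 1 (1990).
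\bibitem{KT} M. Keel and T. Tao, Endpoint Strichartz estimates, \emph{Amer. J. Math.} 120 (1998).
\bibitem{KPV} C. Kenig, G. Ponce and L. Vega, Global well-posedness for semi-linear wave equations, \emph{Comm. Partial Differential Equations} 25 (2000).
\bibitem{LS} H. Lindblad and C. Sogge, On existence and scattering with minimal regularity for semilinear wave equations, \emph{J. Funct. Anal.} 130 (1995).
\bibitem{MSS} G. Mockenhaupt, A. Seeger and C. Sogge, Local smoothing of Fourier integral operators and Carleson--Sj\"olin estimates, \emph{J. Amer. Math. Soc.} 6 (1993).
\bibitem{Pe} H. Pecher, Decay of solutions of nonlinear wave equations in three space dimensions, \emph{J. Funct. Anal.} 46 (1982).
\bibitem{Ra} J. Ramos, A refinement of the Strichartz inequality for the wave equation with applications, \emph{Adv. Math.} 230 (2012).
\bibitem{Roy} T. Roy, Adapted linear-nonlinear decomposition and global well-posedness for solutions to the defocusing cubic wave equation on $\R^3$, \emph{Discrete Contin. Dyn. Syst.} 24 (2009).
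\bibitem{RV} A. Ruiz and L. Vega, Local regularity of solutions to wave equations with time-dependent potentials, \emph{Duke Math. J.} 76 (1994).
\bibitem{St} R. Strichartz, Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations, \emph{Duke Math. J.} 44 (1977).
\bibitem{SZ} Q. Su and Z. Zhao, Global well-posedness and scattering for the three-dimensional defocusing cubic Schr\"odinger equation in $H^s$, $s>\frac12$, arXiv:2609.24830.
\bibitem{Tao} T. Tao, Global regularity of wave maps I. Small critical Sobolev norm in high dimension, \emph{Int. Math. Res. Not.} (2001).
\end{thebibliography}
\end{document}
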